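\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title[Exponential lower bounds for matrix factorizations]{Exponential lower bounds for matrix factorizations}
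\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Buchweitz--Greuel--Schreyer lower bound on the size of a matrix factorization, up to a polynomial factor, for graded factorizations generated in a bounded number of degrees. The result holds on every smooth hypersurface over every field, uniformly in the degree. We also show that the sizes of all nontrivial matrix factorizations of ordinary multiple points of a fixed multiplicity grow exponentially with the dimension. To this end we convert the identity morphism into a hypercohomology class of a complex of line bundles, and test this class against line bundles on a product of projective lines.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $k$ be a field and let $f$ be a power series or a homogeneous polynomial in $n\ge 2$ variables over $k$. A \emph{matrix factorization} of $f$ of \emph{size} $N\geq 1$ is a pair $(A,B)$ of $N\times N$ matrices with $AB=BA=f\cdot \mathrm{id}$. It is \emph{reduced} if all entries of $A$ and $B$ vanish at the origin. Taking the cokernel of $A$ identifies reduced matrix factorizations with maximal Cohen--Macaulay modules without free summands on the hypersurface $f=0$; see \cite{Ei}.

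Suppose that the singularity of $f$ is isolated. Buchweitz, Greuel and Schreyer \cite[Conjectures A and B]{BGS} conjectured that such a module has rank at least $2^{\lfloor (n-3)/2\rfloor}$. Applied to the cokernels of $A$ and $B$, the conjecture predicts that
\begin{equation}\label{eqn: BGS}
N\ \ge\ 2^{\lfloor (n-1)/2\rfloor}
\end{equation}
for every reduced matrix factorization. Both statements are open. To our knowledge, the published lower bounds valid for all matrix factorizations are linear in $n$, even for smooth cubic hypersurfaces.

We do not prove \eqref{eqn: BGS} in general. We obtain the conjectured exponent under a hypothesis on the degrees of the generators. Under weaker hypotheses, one of which concerns $f$ alone, we obtain exponential bounds with smaller bases.

\subsubsection{The conjectured exponent}
Let $S=k[x_1,\dots,x_n]$ and let $f\in S$ be a form of degree $d\ge 2$ defining a smooth hypersurface $X\subset \PP^{n-1}$. A \emph{graded} matrix factorization consists of degree zero maps of graded free modules
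\[ F_0(-d)\xrightarrow{\ B\ }F_1\xrightarrow{\ A\ }F_0 . \]
Its \emph{generator degrees} are the degrees of a homogeneous basis of $F_0$.

\begin{Thm}\label{thm: sharp}
Let $(A,B)$ be a reduced graded matrix factorization of $f$ with at most $s$ distinct generator degrees. Then its size satisfies
\[ N\ \ge\ \frac{2^{n/2}}{n^{5s+1}} . \]
\end{Thm}

Nothing is assumed about $F_1$, about $d$, or about the characteristic of $k$. The base $\sqrt2$ is optimal already for $s=1$. Indeed, for $d$ even and $k=\mathbb{C}$, substituting $x_j^{d/2}$ for $x_j$ in a spinor factorization of $\sum x_j^2$ gives a factorization of $\sum x_j^d$ which has one generator degree and attains \eqref{eqn: BGS}.

\begin{Cor}\label{cor: ACM}
Let $n\geq 3$, and let $E$ be an arithmetically Cohen--Macaulay bundle on $X$ which is not a sum of twists of $\cO_X$. If the module $\bigoplus_j H^0(X,E(j))$ is generated in at most $s$ distinct degrees, then
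\[ \rk E\ \ge\ \frac{2^{n/2}}{d\,n^{5s+1}} . \]
\end{Cor}

Thus $\rk E\ge 2^{n/2-o(n)}$, as the conjecture predicts, when $s=o(n/\log n)$ and $\log d=o(n)$.

\subsubsection{Exponential growth}
For an exponential bound it is enough to control the generator degrees modulo $d$.

\begin{Thm}\label{thm: residues}
Let $(A,B)$ be a reduced graded matrix factorization of $f$ whose generator degrees lie in at most $t$ residue classes modulo $d$. Then
\[ N\ \ge\ \frac{1}{2n}\exp\Big(\frac{n}{110\,t}\Big). \]
\end{Thm}

One can always take $t=d$. For fixed $d$ the grading can in fact be dispensed with. Let $\fm$ be the maximal ideal of $k[[x_1,\dots,x_n]]$. Let $f\in\fm^2$ be a power series whose Jacobian ideal $J=(\partial_1f,\dots,\partial_nf)$ is $\fm$-primary, and put
\[ L(f):=\min\{L\ge 1 : \fm^{L+l}\subset \fm^l J\text{ for some }l\ge 0\}. \]

\begin{Thm}\label{thm: local}
Let $L=L(f)$. The size of every reduced matrix factorization of $f$ satisfies
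\[ N\ \ge\ \frac{1}{2nL}\exp\Big(\frac{n}{25\,L}\Big). \]
\end{Thm}

Call $f$ an \emph{ordinary $d$-fold point} if its leading form has degree $d$ and the partial derivatives of that form have no common zero in $\PP^{n-1}$. Then $L(f)\le d-1$ by Nakayama's lemma. A maximal Cohen--Macaulay module of rank $r$ has at most $dr$ generators. Hence, for fixed $d$, the ranks of all nonfree maximal Cohen--Macaulay modules over these singularities grow exponentially with $n$.

\subsection{On the proofs and related works}

\subsubsection{Earlier bounds}
The conjecture is known for quadrics by Kn\"orrer \cite{Kn}, and for the generic polynomial of given degree and strength by Erman \cite{Er}. The general linear bound is due to Bruns \cite{Br}. Polishchuk \cite{Po} obtains \eqref{eqn: BGS} for certain $\ZZ/2$-equivariant factorizations from a Lefschetz formula. Brown and Walker \cite{BW} relate the graded case of \eqref{eqn: BGS} to sheaf cohomology on $X$.

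More is known for Ulrich bundles, that is, when $A$ is a matrix of linear forms. The bound of Bl\"aser, Eisenbud and Schreyer \cite{BES} was improved to a linear one by Lopez, Raychaudhury and Takahashi \cite{LRT}. In characteristic zero, Dhillon, Ramanathan and Visscher \cite{DRV} prove a divisibility theorem for Ulrich ranks. It gives an exponential bound for each fixed $d$, and the conjectured bound for even $d$. The arguments of \cite{LRT,DRV} rest on the Chern character imposed by the Ulrich condition. For the modules considered here the Chern character may be that of a sum of line bundles.

Walker \cite{Wa} proves the total rank conjecture for modules in characteristic different from two by studying the tensor square of a resolution. VandeBogert \cite{Va} treats differential modules with a free flag over regular rings of characteristic two. In other characteristics the analogous statement for complexes fails \cite{IW}. We too work with a square, namely the endomorphism complex, but we use only its identity element.

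\subsubsection{The identity morphism}
Away from the singular point the identity is locally null-homotopic. Products of the local homotopies form a \v{C}ech cochain, familiar from the residue formula of Kapustin and Li; see \cite{DM,Mu}. We regard this cochain as a cocycle in a bounded complex $\cQ$ of sums of line bundles, whose rank is quadratic in $N$. Its class stays nonzero after multiplication by any nonzero section of a line bundle. Counting sections then bounds the rank of $\cQ$ from below.

Testing a complex against line bundles on $(\PP^1)^m$ is the method of Eisenbud and Schreyer \cite{ES}; see also Eisenbud and Erman \cite{EE}. The passage to an arbitrary projective variety by means of Frobenius is due to Ma \cite{Ma} and to Iyengar, Ma and Walker \cite{IMW}. The test polynomial of \S~\ref{sub: Chebyshev}, which combines prescribed integer zeros with a Chebyshev factor, is a standard device in approximation theory; see for example \cite{KLS}.

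\subsubsection{The graded case}
To get bounds independent of $d$ we cut the periodic resolution at a real number $\xi$, chosen by the covering argument behind the Hardy--Littlewood maximal inequality. We keep only the morphisms which cross the cut. The resulting class may vanish at the generic point of $X$. We detect it on a subvariety, whose codimension is controlled by the class inequality of Avramov, Buchweitz and Iyengar \cite{ABI}.

\subsection{Conventions and notation}
The hypotheses of our theorems persist under field extension, so we assume that $k$ is algebraically closed. Varieties are integral. Complexes are indexed homologically, so that $H^i(\cQ_i)$ contributes to the hypercohomology group $\HH^0(\cQ)$. We write $h^i$ for $\dim_kH^i$.

\section{Marked complexes}

\subsection{The basic inequality}
Let $Z$ be a projective variety of dimension $m\ge1$ with a very ample line bundle $\cO_Z(1)$. We regard its function field $K$ as a constant sheaf.

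\begin{Def}
A \emph{marked complex} on $Z$ is a triple $(\cQ,\kappa,\tau)$, where
\begin{itemize}
\item $\cQ$ is a bounded complex in degrees $i\ge 0$ whose terms are finite sums $\cQ_i=\bigoplus_{y\in\ZZ}\cO_Z(-y)^{b_{i,y}}$;
\item $\kappa$ is an element of $\HH^0(Z,\cQ)$;
\item $\tau:\cQ\to K$ is a morphism of complexes of $\cO_Z$-modules such that $\tau(\kappa)=1$.
\end{itemize}
\end{Def}

\begin{Prop}\label{prop: basic}
Let $(\cQ,\kappa,\tau)$ be a marked complex on $Z$ and let $z_1,\dots,z_m$ be positive real numbers. Put
\[ P(y)=\prod_{j=1}^m\Big(1-\frac{y}{z_j}\Big),\qquad \iota(y)=\#\{j: z_j<y\}. \]
Then
\begin{equation}\label{eqn: basic}
1\ \le\ \sum_{y\in\ZZ} b_{\iota(y),y}\,|P(y)| .
\end{equation}
\end{Prop}

We postpone the proof to \S~\ref{sec: asymptotic}. Note that $P(y)$ and $\iota(y)$ do not change when $y$ and all the $z_j$ are divided by the same positive number. We may therefore measure twists in any convenient unit.

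\subsection{A Chebyshev estimate}\label{sub: Chebyshev}

\begin{Cor}\label{cor: Chebyshev}
Let $(\cQ,\kappa,\tau)$ be a marked complex on $Z$. Suppose that there are $\sigma,R>0$ such that $i+1\le y/\sigma\le R$ whenever $b_{i,y}\neq0$. If $w$ is an odd positive integer with $w(m-w)\ge e^2R$, then
\[ \sum_{i=0}^m\rk\cQ_i\ \ge\ \exp\Big(\frac{m-w}{w}\Big). \]
\end{Cor}

\begin{proof}
We measure twists in the unit $\sigma$. Let $\ell=\lfloor m/w\rfloor$, so that $\ell w^2\ge e^2R$. Define a polynomial $g$ of degree $(w-1)/2$ by
\[ g(R\sin^2\phi)=\frac{\sin w\phi}{w\sin\phi}. \]
Its roots are the positive numbers $R\sin^2(j\pi/w)$ for $1\le j\le (w-1)/2$. Moreover $g(0)=1$, and $g(y)^2\le R/(w^2y)$ for $0<y\le R$. We apply Proposition~\ref{prop: basic} to the roots of the polynomial
\[ P(y)=\prod_{j=1}^{\ell}\Big(1-\frac yj\Big)\cdot g(y)^{2\ell}\cdot\Big(1-\frac yR\Big)^{m-\ell w}, \]
which has degree $m$.

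Consider a twist $y$ occurring in $\cQ_{\iota(y)}$, so that $\iota(y)+1\le y\le R$. If $y\le\ell$, then $\iota(y)\ge\lceil y\rceil-1$. Hence $y$ is an integer and $P(y)=0$. If $y>\ell$, then
\[ |P(y)|\le\frac{y^\ell}{\ell!}\Big(\frac{R}{w^2y}\Big)^\ell\le\Big(\frac{eR}{\ell w^2}\Big)^\ell\le e^{-\ell}. \]
By \eqref{eqn: basic}, the sum of the ranks is at least $e^\ell$.
\end{proof}

\subsection{The \v{C}ech cochain of the identity}\label{sub: Cech}
The classes $\kappa$ will come from the following construction. Let $(\cA,\delta)$ be a sheaf of differential $\ZZ$-graded or $\ZZ/2$-graded algebras on a space covered by open sets $U_1,\dots,U_n$. Suppose that $h_j\in\cA(U_j)$ has degree one and satisfies $\delta h_j=1$. Define \v{C}ech $i$-cochains $h^{(i)}$, for $0\le i\le n-1$, by
\[ h^{(i)}_{j_0\dots j_i}=h_{j_0}h_{j_1}\cdots h_{j_i}\qquad(j_0<\dots<j_i). \]
By the Leibniz rule, $\delta h^{(i)}=\check d\,h^{(i-1)}$ for $i\ge1$, where $\check d$ is the \v{C}ech differential. We use the total differential $\check d+(-1)^i\delta$ on $i$-cochains. Then the cochain
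\begin{equation}\label{eqn: cochain}
\mathbf h=\sum_{i=0}^{n-1}(-1)^{\binom i2}h^{(i)}
\end{equation}
has total differential $1$.

\section{The local case}

\subsection{The complex of polar parts}
Let $f$ and $L$ be as in Theorem~\ref{thm: local}. Let $(A,B)$ be a reduced matrix factorization of size $N$, and put
\[ D=\begin{pmatrix}0&A\\ B&0\end{pmatrix}. \]
We regard $D$ as an odd matrix on the superspace $k^{N|N}$.

\begin{Prop}\label{prop: local}
There is a marked complex on $\PP^{n-1}$ with terms
\[ \cQ_i=\bigoplus_{y=i+1}^{nL}\cO(-y)^{2N^2}\qquad(i\ge0). \]
\end{Prop}

\begin{proof}
On $\PP^{n-1}$ let $\cL^{\ge a}=\prod_{l\ge a}\cO(l)$ and $\cL=\bigcup_a\cL^{\ge a}$. This is a filtered sheaf of rings. Expansion in homogeneous components makes an element of $\fm^a$ a global section of $\cL^{\ge a}$. Let
\[ \cA=\End(k^{N|N})\otimes_k\cL, \]
with the induced filtration, and let $\delta$ be the supercommutator with $D$. Since $D^2=f$ is central, $\delta^2=0$. Since the factorization is reduced,
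\begin{equation}\label{eqn: raise}
\delta(\cA^{\ge a})\subset\cA^{\ge a+1}.
\end{equation}
For $0\le i<nL$ let $\cQ_i$ be the part of $\cA^{\ge -nL}/\cA^{\ge -i}$ of parity $i+1$, and put $\cQ_i=0$ otherwise. By \eqref{eqn: raise}, $\delta$ makes $\cQ$ a complex. Its terms are as stated.

Choose $l$ with $\fm^{L+l}\subset\fm^lJ$ and write $x_j^{L+l}=\sum_r g_{jr}\,\partial_rf$ with $g_{jr}\in\fm^l$. Differentiating $D^2=f$ gives $\delta(\partial_rD)=\partial_rf$. So on $U_j=\{x_j\ne0\}$ the odd section
\[ h_j=x_j^{-L-l}\sum_r g_{jr}\,\partial_rD\ \in\ \cA^{\ge-L}(U_j) \]
satisfies $\delta h_j=1$. The cochain $h^{(i)}$ has parity $i+1$ and takes values in $\cA^{\ge-nL}$, so it has an image with values in $\cQ_i$. As $\cQ_{-1}=0$, the image of \eqref{eqn: cochain} is a cocycle. Let $\kappa$ be its class.

For an odd local section $\psi$ of $\cA^{\ge-nL}$, let $\tau(\psi)$ be the component in $\cO=\cO(0)$ of the $(1,1)$ entry of $\delta\psi$. By \eqref{eqn: raise}, $\tau$ factors through $\cQ_0$. It vanishes on the image of $\cQ_1$ because $\delta^2=0$. Finally $\tau(h_j)=1$ for all $j$, so $\tau(\kappa)=1$.
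\end{proof}

\subsection{Proof of Theorem \ref{thm: local}}
Put $\rho=n/L$. By convexity, $\exp(\rho/25)\le 2\max(1,\rho)$ for $\rho\le140$, and in that range there is nothing to prove.

Let $\rho\geq140$. We apply Corollary~\ref{cor: Chebyshev} to the complex of Proposition~\ref{prop: local}, with
\[ m=n-1,\qquad \sigma=1,\qquad R=nL,\qquad w=8L+1 . \]
Here $m-w\ge n-10L\ge 13n/14$. Hence $w(m-w)\ge\frac{52}{7}nL>e^2R$ and $(m-w)/w\ge n/(10L)$. We obtain $2n^2LN^2\ge\exp(n/(10L))$, which implies the theorem. \qed

\section{The graded case}

In this section $f\in S$ is a form of degree $d\geq 2$ defining a smooth hypersurface $X$, and $(A,B)$ is a reduced graded matrix factorization of size $N$.

\subsection{Weights and levels}
Put $T_{2l}=F_0(-ld)$ and $T_{2l+1}=F_1(-ld)$ for $l\in\ZZ$. Let $D:T_j\to T_{j-1}$ be given alternately by $A$ and $B$. Homogeneous bases of $F_0$ and $F_1$ give a basis of $T=\bigoplus_jT_j$. For a basis element $\alpha$ of $T_j$ we write $|\alpha|=j$, and we call $\alpha$ even or odd according to the parity of $j$. We call its internal degree $a(\alpha)$ the \emph{weight} of $\alpha$.

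The periodicity of $T$ is a permutation $\theta$ of the basis with $|\theta\alpha|=|\alpha|+2$ and $a(\theta\alpha)=a(\alpha)+d$. Extending it $S$-linearly, we have
\begin{equation}\label{eqn: D2}
D\theta=\theta D,\qquad D^2=f\,\theta^{-1}.
\end{equation}
Since the factorization is reduced, $D\alpha$ involves only basis elements of weight strictly smaller than $a(\alpha)$.

Let $\Lambda=\{\dots<\lambda_0<\lambda_1<\cdots\}$ be the set of weights of the even basis elements. It is a union of residue classes modulo $d$. Let $t$ be their number. Define the \emph{level} of a basis element by
\[ \nu(\alpha)=\begin{cases}2j&\text{if $\alpha$ is even and }a(\alpha)=\lambda_j,\\ 2j+1&\text{if $\alpha$ is odd and }\lambda_j<a(\alpha)\le\lambda_{j+1}.\end{cases} \]
The following two properties are immediate from the definition.
\begin{enumerate}
\item[(L1)] If $\alpha$ and $\beta$ have opposite parity and $a(\alpha)<a(\beta)$, then $\nu(\alpha)<\nu(\beta)$. In particular $D$ strictly lowers levels.
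\item[(L2)] If $\nu(\alpha)\le2j\le\nu(\beta)$, then $a(\alpha)\le\lambda_j\le a(\beta)$.
\end{enumerate}

\subsection{The cut}

\begin{Lem}\label{lem: cut}
There is $\xi\in\RR\setminus\ZZ$ such that every bounded interval $I$ containing $\xi$ has length
\[ |I|\ \ge\ \frac{d}{3t}\,\#(I\cap\Lambda). \]
\end{Lem}

\begin{proof}
It suffices to consider open intervals. Call a bounded open interval \emph{crowded} if it violates the inequality. Since $\#(I\cap\Lambda)\le t(|I|/d+1)$, a crowded interval has length less than $d/2$.

Suppose that the crowded intervals cover $\RR\setminus\ZZ$. For a positive integer $M$, choose a compact subset of $[0,Md]\setminus\ZZ$ of measure at least $Md-1$, and a minimal finite cover of it by crowded intervals. By minimality, no point lies in three of these intervals, and all of them are contained in $[-d,(M+1)d)$. Summing their lengths gives
\[ Md-1\ \le\ \frac{d}{3t}\cdot2t(M+2), \]
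which is false for large $M$.
\end{proof}

We fix such a $\xi$. Let $W\subset T$ be the free module spanned by the basis elements with $\xi<a(\alpha)<\xi+d$. It has rank $2N$, and $T=\bigoplus_l\theta^lW$. Write $D|_W=\sum_{l\ge0}\theta^{-l}D_l$ with $D_l\in\End_S(W)$. From \eqref{eqn: D2} we get
\begin{equation}\label{eqn: window}
D_0^2=0,\qquad D_0D_1+D_1D_0=f .
\end{equation}
Thus $(W,D_0)$ is a bounded complex of graded free $S$-modules.

We use the following case of the class inequality \cite[Theorem 4.1]{ABI}. Let $P$ be a finitely generated differential $S$-module with nonzero homology. Suppose that it has a filtration $0=P^{-1}\subset P^0\subset\dots\subset P^c=P$ with free subquotients, and that the differential maps each $P^j$ to $P^{j-1}$. Then the annihilator of $H(P)$ has height at most $c$.

\begin{Lem}\label{lem: support}
The support in $\PP^{n-1}$ of the homology of $(W,D_0)$ is contained in $X$. If $2t<n$, it has dimension at least $n-1-2t$.
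\end{Lem}

\begin{proof}
By \eqref{eqn: window}, $f$ annihilates the homology. The homology is nonzero because $W$ is a nonzero bounded minimal complex. The basis elements of $W$ occupy $t$ even levels and at most $t+1$ odd levels. By (L1), the filtration by level satisfies the hypothesis of the class inequality with $c=2t$.
\end{proof}

\subsection{Morphisms across the cut}

\begin{Prop}\label{prop: graded}
Let $1\le m\le n-1-2t$. There are a closed subvariety $Z\subset X$ of dimension $m$ and a marked complex $(\cQ,\kappa,\tau)$ on $Z$ with the following properties.
\begin{enumerate}
\item $\rk\cQ_i\le2nN^2$ for every $i$.
\item If $b_{i,y}\ne0$, then $\frac{d}{3t}\big\lceil\frac{i+1}{2}\big\rceil\le y\le nd$.
\item Suppose that the generator degrees lie in an interval of length $(s-1)d$. If $b_{i,y}\ne0$, then $|y-(i+1)d/2|\le sd$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $Z$ be any $m$-dimensional closed subvariety of the support in Lemma~\ref{lem: support}, and let $\eta$ be its generic point. In this proof $T$ and $W$ denote the associated sheaves restricted to $Z$. Since $f$ vanishes on $Z$, $(T,D)$ is a complex. Let $G\subset T$ be the subcomplex spanned by the basis elements of weight less than $\xi$, and let $H=T/G$.

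\emph{The complex.} Put
\[ \cC_i=\bigoplus_j\sHom(G_j,H_{j+i+1}),\qquad\delta\psi=D\psi-(-1)^{i+1}\psi D . \]
The sum is finite, because $G_j=0$ for $j\gg0$ and $H_j=0$ for $j\ll0$. The sheaf $\cC_i$ is a sum of line bundles indexed by the pairs $(\alpha,\beta)$ of basis elements with
\[ a(\alpha)<\xi<a(\beta),\qquad|\beta|-|\alpha|=i+1 . \]
The summand indexed by $(\alpha,\beta)$ is $\cO_Z(-y)$, where $y=a(\beta)-a(\alpha)$. Every nonzero component of $\delta$ lowers $i$ by one. It also lowers $y$, and by (L1) it lowers $\nu(\beta)-\nu(\alpha)$ by at least one.

Hence the summands with $y\le nd$ form a subcomplex $\cC'$. It has finite rank, since only finitely many basis elements have weight within $nd$ of $\xi$. For the same reasons, the summands of $\cC'$ for which $i<0$ or $\nu(\beta)-\nu(\alpha)\le i$ form a subcomplex $\cN$. By (L1), $\cN_0=0$. We set $\cQ=\cC'/\cN$.

\emph{The class.} Since $X$ is smooth, the open sets $U_j=Z\cap\{\partial_jf\ne0\}$ cover $Z$. On $U_j$ put
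\[ h_j=\frac{\theta\circ\partial_jD}{\partial_jf}. \]
The entry of $h_j$ from $\alpha$ to $\beta$ is homogeneous of degree $a(\alpha)-a(\beta)$. So $h_j$ is an endomorphism of $T|_{U_j}$ of homological degree one. It raises weights by less than $d$. Differentiating \eqref{eqn: D2} over $S$ gives $Dh_j+h_jD=1$.

Apply \S~\ref{sub: Cech} to the endomorphism algebra of $T$. Restricting an endomorphism to $G$ and projecting to $H$ commutes with the differentials and kills the identity. So it takes the cochain \eqref{eqn: cochain} to a cocycle with values in $\cC$. A product of at most $n$ of the $h_j$ raises weights by less than $nd$, so this cocycle has values in $\cC'$. Let $\kappa\in\HH^0(Z,\cQ)$ be the class of its image.

\emph{The functional.} The complex $W_\eta$ of $K$-vector spaces is not exact, by the choice of $Z$ and Nakayama's lemma. We have $W=\theta G/G$, and $\theta G$ is a twist of a shift of $G$. Therefore $G_\eta$ is not exact. Choose a cycle $v\in(G_l)_\eta$, for some $l$, which is not a boundary in $G_\eta$. Choose also $j$ with $\eta\in U_j$.

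Since $Dh_jv=v$, the image of $h_jv$ in $H_\eta$ is a cycle. It is not a boundary, for an equality $h_jv=Dv'+v''$ with $v''\in G_\eta$ would give $v=Dv''$. Hence there is a linear form $\mu:(H_{l+1})_\eta\to K$ which vanishes on boundaries and takes the value $1$ on the image of $h_jv$. Define
\[ \tau:\cQ_0=\cC'_0\to K,\qquad\tau(\psi)=\mu(\psi_\eta v). \]
Then $\tau\circ\delta=0$, since $Dv=0$ and $\mu D=0$. Evaluating on $U_j$ gives $\tau(\kappa)=1$.

\emph{The estimates.} Up to the simultaneous action of $\theta$, there are $2N^2$ pairs $(\alpha,\beta)$ with $|\beta|-|\alpha|=i+1$. If $y\le nd$, at most $n$ translates of a pair satisfy $a(\alpha)<\xi<a(\beta)$. This proves (1).

For a summand of $\cQ_i$ we have $\nu(\beta)-\nu(\alpha)\ge i+1$. By (L2), the interval $[a(\alpha),a(\beta)]$ contains at least $\lceil(i+1)/2\rceil$ points of $\Lambda$. It also contains $\xi$, so (2) follows from Lemma~\ref{lem: cut}.

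For (3), let the generator degrees lie in $[a_-,a_+]$ with $a_+-a_-=(s-1)d$. No column of $A$ and no row of $B$ is zero, so the basis of $F_1$ has weights in $[a_-,a_++d]$. Thus for every basis element $\alpha$ of $T$ the number $a(\alpha)-|\alpha|d/2$ lies in $[a_--d/2,\,a_++d/2]$. This interval has length $sd$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: sharp}}

\subsubsection{Removing gaps}
Suppose that $a$ is a generator degree and that the next one is at least $a+d$. Let $F_0'\subset F_0$ be spanned by the basis elements of degree at most $a$, and $F_1'\subset F_1$ by those of degree at most $a+d$. Since $A$ and $B$ strictly lower weights, $A(F_1')\subset F_0'$ and $B(F_0'(-d))\subset F_1'$. The restrictions form a reduced graded matrix factorization of smaller size and with fewer generator degrees.

It is enough to prove the theorem for the smaller factorization. We may therefore assume that consecutive generator degrees differ by less than $d$. They then lie in an interval of length $(s-1)d$.

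\subsubsection{The choice of roots}
Put $c=2s$ and $u=\lceil n/2\rceil$. If $c\ge u$, then $n^{5s+1}\ge2^{n/2}$ and there is nothing to prove. So let $c\le u-1$, which implies $u+c\le n$. As $t\le s$, Proposition~\ref{prop: graded} applies with $m=n-1-c$.

We measure twists in the unit $d/2$. By parts (2) and (3) of the proposition, a twist $y$ occurring in $\cQ_i$ satisfies
\begin{equation}\label{eqn: band}
\max(1/c,\ i+1-c)\ \le\ y\ \le\ i+1+c .
\end{equation}
In Proposition~\ref{prop: basic} we take the nondecreasing sequence
\[ z_j=\begin{cases}1/c&\text{for }1\le j\le c,\\ j-c&\text{for }c<j\le u-1,\\ j+1+c&\text{for }u\le j\le m.\end{cases} \]
It consists of $c$ copies of $1/c$ and of the integers in $[1,n]$ outside $[u-c,u+c]$.

Let $y$ occur in $\cQ_i$. If $i<u-1$, then $y\ge z_{i+1}$ by \eqref{eqn: band}, so either $P(y)=0$ or $\iota(y)>i$. If $u\le i\le m$, then $y\le z_i$, so $\iota(y)<i$. Thus only $\cQ_{u-1}$ contributes to \eqref{eqn: basic}, and
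\begin{equation}\label{eqn: middle}
1\ \le\ 2nN^2\max_{u-c\le y\le u+c}|P(y)| .
\end{equation}

\subsubsection{The estimate}
Let $u-c\le y\le u+c$. The roots equal to $1/c$ contribute at most $(cn)^c$ to $|P(y)|$. For the other roots we have
\begin{align*}
\prod_{l=1}^{u-c-1}(y-l)&\le\frac{(u+c-1)!}{(2c)!}\le\frac{(u-1)!\,n^c}{(2c)!},\\
\prod_{l=u+c+1}^{n}(l-y)&\le\frac{(n-u+c)!}{(2c)!}\le\frac{(n-u)!\,n^c}{(2c)!},
\end{align*}
and the product of these roots is at least $n!/n^{2c+1}$. Since $\binom{n-1}{u-1}$ is a largest binomial coefficient of order $n-1$,
\[ \frac{n!}{(u-1)!\,(n-u)!}=n\binom{n-1}{u-1}\ge2^{n-1}. \]
Using $c^c\le(2c)!$ and $(2c)!\ge4$, we find
\[ |P(y)|\ \le\ \frac{c^c}{((2c)!)^2}\,n^{5c+1}\,2^{1-n}\ \le\ n^{5c+1}\,2^{-n-1}. \]
Now \eqref{eqn: middle} gives $N^2\ge2^n/n^{10s+2}$. \qed

\subsection{Proof of Corollary \ref{cor: ACM}}
Remove the free summands of $\bigoplus_jH^0(X,E(j))$. What remains is a nonzero maximal Cohen--Macaulay module, of rank $r\le\rk E$. Its minimal presentation over $S$ is the matrix $A$ of a reduced graded matrix factorization with at most $s$ generator degrees. The determinant of $A$ is a nonzero scalar multiple of $f^r$, and it vanishes to order at least $N$ at the origin. Hence $N\le dr$, and Theorem~\ref{thm: sharp} applies. \qed

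\subsection{Proof of Theorem \ref{thm: residues}}
We may take $t$ to be the exact number of residue classes. Put $\rho=n/t$. By convexity, $\exp(\rho/110)\le2\max(1,\rho)$ for $\rho\le800$, and in that range there is nothing to prove.

Let $\rho\ge800$. By Proposition~\ref{prop: graded}(2), we can apply Corollary~\ref{cor: Chebyshev} with
\[ m=n-1-2t,\qquad\sigma=\frac d{6t},\qquad R=6tn,\qquad w=50t+1 . \]
Indeed $m-w\ge n-54t\ge0.93\,n$, so that $w(m-w)\ge46\,tn>e^2R$. Also $(m-w)/w\ge n/(55t)$. Together with Proposition~\ref{prop: graded}(1), this gives $2n^2N^2\ge\exp(n/(55t))$, and the theorem follows. \qed

\begin{Rmk}
Let $f$ be any form for which the locus $f=\partial_1f=\dots=\partial_nf=0$ has codimension $n'\ge2$ in $\mathbb A^n$. By Bertini's theorem, the restriction of $f$ to a general linear subspace of dimension $n'$ defines a smooth hypersurface. A reduced graded matrix factorization restricts to one of the same size and with the same generator degrees. So Theorems~\ref{thm: sharp} and \ref{thm: residues} hold for $f$ with $n'$ in place of $n$.
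\end{Rmk}

\section{Asymptotic cohomology}\label{sec: asymptotic}

It remains to prove Proposition~\ref{prop: basic}.

\subsection{Products of projective lines}

\begin{Lem}\label{lem: asymptotic}
Let $\cF$ be a coherent sheaf of generic rank $r$ on $(\PP^1)^m$. Let $v\in\QQ^m$, and for each positive integer $q$ let $b(q)\in\ZZ^m$ be such that $b(q)-qv$ is bounded. Then
\[ \lim_{q\to\infty}\frac{h^i(\cF\otimes\cO(b(q)))}{q^m}=\begin{cases}r\,|v_1\cdots v_m|&\text{if }i=\#\{j:v_j<0\},\\0&\text{otherwise.}\end{cases} \]
\end{Lem}

\begin{proof}
For a line bundle this follows from the K\"unneth formula. In general, sections of a sufficiently positive twist of $\cF$ give an injection $\cO(-a,\dots,-a)^r\to\cF$ whose cokernel $\cF'$ has support of dimension less than $m$. It suffices to show that $h^i(\cF'\otimes\cO(b(q)))=O(q^{m-1})$ for all $i$.

Let $M$ be a common denominator of the $v_j$. The vector $b(q)-\lfloor q/M\rfloor Mv$ takes finitely many values. The claim therefore follows from the standard estimate $h^i(\mathcal G\otimes\mathcal M^{\otimes l})=O(l^{\dim Y})$, valid for a coherent sheaf $\mathcal G$ and a line bundle $\mathcal M$ on a projective scheme $Y$ \cite[Proposition 1.31]{De}.
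\end{proof}

\subsection{Proof of Proposition \ref{prop: basic}}

\subsubsection{Reductions}
Each term of \eqref{eqn: basic} is continuous in $(z_1,\dots,z_m)$, because $P(y)$ vanishes wherever $\iota(y)$ jumps. So we may assume that the $z_j$ are rational.

After clearing denominators we may replace $\tau$ by a morphism of complexes $\tau':\cQ\to\cO_Z(a)$ such that $\gamma=\tau'(\kappa)$ is a nonzero section of $\cO_Z(a)$.

Suppose that $k$ has characteristic zero. The embedded variety $Z$, the complex $\cQ$, the morphism $\tau'$ and a \v{C}ech cocycle representing $\kappa$ are defined over a finitely generated subring of $k$. Over a dense open subset of its spectrum, the geometric fibers of $Z$ are integral of dimension $m$ \cite[\S~9.7]{EGA}, and $\gamma$ is nonzero on them. Passing to a geometric fiber over a closed point does not change the numbers $b_{i,y}$. We may thus assume that $k$ has characteristic $p>0$.

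\subsubsection{Counting sections}
Choose a finite linear projection $Z\to\PP^m$. Multiplication of binary linear forms defines a finite flat morphism $(\PP^1)^m\to\PP^m$, under which $\cO(1)$ pulls back to $\cO(1,\dots,1)$. Let $Z'$ be an irreducible component of $Z\times_{\PP^m}(\PP^1)^m$, with its reduced structure. The projections $Z'\to Z$ and $\pi:Z'\to(\PP^1)^m$ are finite and surjective.

For a power $q$ of $p$, let $\varphi:Z'\to Z$ be the absolute $q$-th power Frobenius of $Z'$ followed by the projection. Then $\varphi^*\cO_Z(1)\cong\pi^*\cO(q,\dots,q)$ and $\varphi^*\gamma\ne0$. Put
\[ V=\pi^*\cO(\lfloor qz_1\rfloor,\dots,\lfloor qz_m\rfloor). \]
Multiplication by $\varphi^*\kappa$ is a $k$-linear map
\[ H^0(Z',V)\longrightarrow\HH^0(Z',\varphi^*\cQ\otimes V). \]
Its composition with $\varphi^*\tau'$ is multiplication by $\varphi^*\gamma$. As $Z'$ is integral, the map is injective. The hypercohomology spectral sequence now gives
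\[ h^0(V)\ \le\ \sum_{i,y}b_{i,y}\ h^i\big(V\otimes\pi^*\cO(-qy,\dots,-qy)\big). \]
Divide by $q^m$ and let $q$ tend to infinity. By Lemma~\ref{lem: asymptotic}, applied to the sheaf $\pi_*\cO_{Z'}$ of positive generic rank, we obtain
\[ \prod_{j=1}^mz_j\ \le\ \sum_yb_{\iota(y),y}\prod_{j=1}^m|z_j-y| . \]
This is \eqref{eqn: basic}. \qed

\end{document}
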